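\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools}
\usepackage[centering]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\dist}{dist}

\title[The critical disorder of the random phase XY model]{The critical disorder of the two-dimensional XY model with random phase shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the XY model on $\Z^2$ with independent Gaussian phase shifts of variance $\sigma\geq\pi/8$ has exponentially decaying disorder-averaged correlations at every temperature. The loss of order above $\pi/8$ was predicted by Rubinstein, Shraiman and Nelson in 1983. The result also holds for the Villain model with a vortex core energy and a random core potential. For this family we prove that $\pi/8$ is the exact threshold in the limit of small vortex fugacity. On the Nishimori line we show that the stiffness is either zero or at least $8/\pi$, four times the Nelson--Kosterlitz value. The threshold arises as the critical point of a multiplicative chaos attached to half a vortex.
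\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations and background}

The XY model with random phase shifts is the system of angles $\theta_x$, $x\in\Z^2$, with Gibbs weight
\begin{equation}\label{eq:XY}
\exp\Big(\frac1T\sum_{e=(x,y)}\cos(\theta_y-\theta_x-A_e)\Big),
\end{equation}
where the $A_e$ are quenched independent random variables, usually centered Gaussians of variance $\sigma$. Rubinstein, Shraiman and Nelson~\cite{RSN} used it to describe magnets with random Dzyaloshinskii--Moriya interactions. It also models Josephson junction arrays with geometric disorder; see~\cite{APV} for references. Without disorder, correlations decay as a power of the distance at low temperature, by the theorem of Fr\"ohlich and Spencer~\cite{FS}. This is called quasi-long-range order.

The phase shifts act on vortices through a log-correlated random potential. The deepest wells of this potential have the same logarithmic order as the elastic energy of a vortex, so enough disorder should unbind vortices even at zero temperature. This article determines how much disorder quasi-long-range order can withstand.

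\subsection{The value $\pi/8$ and earlier rigorous results}

The renormalization analysis of~\cite{RSN} predicts that there is no ordered phase at any temperature when $\sigma>\pi/8$, and that this value is attained as the vortex fugacity tends to zero. It also predicts a return to disorder at low temperature, in a region which contains the whole line $T=\sigma$. The second prediction was revised in~\cite{NSKL,CF,CLD}, where the low temperature phase boundary is the line on which the renormalized disorder equals $\pi/8$. These arguments are not rigorous, and the existence of the ordered phase was itself questioned in~\cite{MW}.

Exact identities are available on the \emph{Nishimori line}, where the Gibbs weight of an edge is proportional to the density of its phase shift. Ozeki and Nishimori~\cite{ON} used them to show that order at some temperature implies order on this line. Garban and Spencer~\cite{GS}, building on~\cite{AMMSS}, proved long-range order on the line at weak disorder in dimensions $d\geq3$, while~\cite{AMMSS} excludes it for $d=2$. In two dimensions, exponential decay is known at high temperature. At very strong disorder one can compare with bond percolation~\cite{AMMSS,PW}, a method which takes no account of vortices. The results of~\cite{DG,DEG} on disordered planar models concern unfrustrated couplings. To our knowledge, neither half of the prediction $\pi/8$ has been proved before.

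\subsection{Main results}

Edges of $\Z^2$ are oriented in the positive coordinate directions. A $1$-form is a real function on edges, $d\theta$ is the gradient of $\theta$, and $dv(p)$ is the counterclockwise circulation of $v$ around the plaquette $p$. Plaquettes are identified with their centers. We consider two types of disorder $\omega$.
\begin{itemize}
\item[(G)] $\omega=(A,\eta)$, where $A_e\sim\mathcal N(0,\sigma)$ on edges and $\eta_p\sim\mathcal N(0,\tau)$ on plaquettes are independent, and $\sigma,\tau>0$.
\item[(C)] $\omega=A$, where the $A_e\in\R/2\pi\Z$ are independent with a common smooth, positive and even density. In this case plaquette components are ignored in all formulas.
\end{itemize}
We write $e^{-V}$ for the density of $A_e$ and $\cI\coloneqq\E[V'(A_e)^2]$ for its Fisher information. In case (G), $\cI=1/\sigma$.

An \emph{$\ell$-block} is a square $B=z+[0,\ell]^2$ with $z\in\Z^2$. Its inner edges are the edges of $B$ not contained in $\partial B$. The gauge group of $B$ is
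\[
\Gamma_B\coloneqq\big\{g=(v,q)~;~v\text{ is supported on the inner edges of }B,\ dv=2\pi q,\ q\text{ is integer-valued}\big\}.
\]
Equivalently, $v=d\theta+2\pi m$, with $\theta$ supported in the interior of $B$ and $m$ an integer-valued form on the inner edges. The group acts on $\omega$ by addition. The character
\[
\chi_{xy}(g)\coloneqq\exp\Big(i\int_x^yv\Big)=e^{i(\theta_y-\theta_x)}
\]
does not depend on the lattice path from $x$ to $y$.

The \emph{Villain model with core energy} in $\Lambda_R=[-R,R]^2$, with zero boundary angles, is the probability measure $\langle\cdot\rangle_R$ on $\Gamma_{\Lambda_R}$ whose density with respect to Haar measure is proportional to
\begin{equation}\label{eq:Villain}
\exp\Big(-\frac1{2T}\|v-A\|^2-\kappa\|q-\eta\|^2\Big).
\end{equation}
For $\kappa=0$ this is the usual Villain model. The second term gives vortices a core energy and a local random potential, as in~\cite{CLD}. Small fugacity means large $\kappa$.

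A measurable function $F(\omega)$ with $|F|\leq1$ is an \emph{$(x,y)$-correlator} if $F(\omega+g)=\chi_{xy}(g)F(\omega)$ for all $g\in\Gamma_{x+\Lambda_D}$, where $D=|x-y|_\infty$. By a change of variables, the Gibbs average of $e^{i(\theta_y-\theta_x)}$ for~\eqref{eq:XY} or~\eqref{eq:Villain} is a correlator. This holds for all $T$ and $\kappa$, in any box containing $x+\Lambda_D$, and with any deterministic boundary condition.

\begin{theo}[Absence of order above $\pi/8$]\label{th:Decay}
Suppose that $\cI\leq8/\pi$, which in case \textup{(G)} means $\sigma\geq\pi/8$. There are $C,c>0$, depending only on the law of $\omega$, such that every $(x,y)$-correlator satisfies
\[
|\E[F]|\leq Ce^{-c|x-y|}.
\]
In particular, $\E\langle\cos(\theta_x-\theta_y)\rangle$ decays exponentially in the models~\eqref{eq:XY} and~\eqref{eq:Villain}, uniformly in $T$ and $\kappa$.
\end{theo}

\begin{theo}[Quasi-long-range order below $\pi/8$]\label{th:Order}
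Let $0<\sigma<\pi/8$ and $\delta>0$. There are $\tau_0,c>0$ with the following property. For disorder \textup{(G)} with $\tau<\tau_0$, the model~\eqref{eq:Villain} on the Nishimori line $T=\sigma$, $\kappa=1/(2\tau)$ satisfies
\[
\forall x\neq y,\qquad\liminf_{R\to\infty}\E\langle\cos(\theta_x-\theta_y)\rangle_R\geq c\,|x-y|^{-\frac{2\sigma}{\pi}-\delta}.
\]
\end{theo}

Let $\sigma_c(\tau)$ be the supremum of those $\sigma$ for which the averaged correlations of~\eqref{eq:Villain} fail to decay exponentially for some $T$ and $\kappa$. The two theorems give
\[
\sigma_c(\tau)\leq\frac\pi8\quad\text{for all }\tau>0,\qquad\lim_{\tau\to0}\sigma_c(\tau)=\frac\pi8 .
\]

Theorem~\ref{th:Decay} follows from a statement about the renormalized disorder. Let $K$ be the stiffness on the Nishimori line, that is, the helicity modulus divided by the temperature. It is defined in Section~\ref{sec:Stiffness}, and $1/K$ plays the role of the renormalized value of $\sigma$.

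\begin{theo}[Universal bound on the jump of the stiffness]\label{th:Jump}
For every disorder of type \textup{(G)} or \textup{(C)}, either $K=0$ or $K\geq8/\pi$. If $K=0$, then the conclusion of Theorem~\ref{th:Decay} holds.
\end{theo}

\begin{rema}
The constant $8/\pi$ is optimal, since in the setting of Theorem~\ref{th:Order} we have $0<K<1/\sigma$. The corresponding constant for the pure model is $2/\pi$~\cite{NK}. For the density proportional to $e^{\cos(a)/\sigma}$ one has $\cI=I_1(1/\sigma)/(\sigma I_0(1/\sigma))$ in terms of Bessel functions, and Theorem~\ref{th:Decay} applies for $\sigma\geq0.323$. Simulations place the threshold of this model at $\sigma\gtrsim0.30$~\cite{APV}.
\end{rema}

\begin{rema}
At a fixed fugacity the threshold is not expected to be universal, and for~\eqref{eq:XY} the value $\pi/8$ is an upper bound. We do not prove order at temperatures below the Nishimori line, nor that $K$ equals $8/\pi$ at the transition. The exponent in Theorem~\ref{th:Order} is twice the spin-wave prediction.
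\end{rema}

\section{Mathematical background}\label{sec:Background}

The letter $C$ denotes a finite constant whose value may vary. In Sections~\ref{sec:Background}--\ref{sec:Strong} and~\ref{sec:Moments}, the lengths $j,\ell,N$ are powers of $2$. The notations $C_j$ and $O_j(\cdot)$ allow a dependence on $j$ and on the law of $\omega$, but never on $N$.

\subsection{Gauge-invariant likelihood ratios}

A block $B$ \emph{owns} its plaquettes, its inner edges, and the edges on its bottom and left sides. Let $\omega_B$ be the corresponding part of the disorder. Blocks with disjoint interiors own independent variables. Let $\cG_B$ be the $\sigma$-algebra of $\Gamma_B$-invariant events depending on $\omega_B$.

A \emph{shift} $h$ is a real function on edges and plaquettes, and $|h|_B$ is the Euclidean norm of its part owned by $B$. Let $D_B(h)$ be the density of the law of $(\omega+h)_B$ with respect to that of $\omega_B$. Its differential at $h=0$ is
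\[
S_B(h)\coloneqq\sum_eh_eV'(A_e)+\frac1\tau\sum_ph_p\eta_p,
\]
where the sums run over the variables owned by $B$. We set
\[
L_B(h)\coloneqq\E[D_B(h)\mid\cG_B],\qquad J_B(h)\coloneqq\E[S_B(h)\mid\cG_B],\qquad I_B(h)\coloneqq\E[J_B(h)^2].
\]
Thus $L_B(h)$ is positive with mean one, and $J_B(h)$ is centered and linear in $h$. Both have moments of all orders.

\begin{lemm}[Basic properties]\label{lem:Basic}
Let $B_1,\dots,B_n$ be blocks with disjoint interiors.
\begin{enumerate}
\item If $f$ is bounded and invariant under every $\Gamma_{B_i}$, and $h$ is supported on the variables owned by these blocks, then $\E[f(\omega+h)]=\E[f\prod_iL_{B_i}(h)]$.
\item If the $B_i$ tile a block $B$, then $J_B(h)=\E[\sum_iJ_{B_i}(h)\mid\cG_B]$.
\item Let $B$ be a $j$-block and $1<a\leq2$. For $h$ in any fixed bounded set,
\begin{gather}
\|L_B(h)-1-J_B(h)\|_{L^3}\leq C_j|h|_B^2,\label{eq:Taylor}\\
\E[L_B(h)^a]\leq\exp\Big(\frac{a(a-1)}2I_B(h)+C_j|h|_B^3\Big).\label{eq:Power}
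\end{gather}
\end{enumerate}
\end{lemm}

\begin{proof}
For (1), write $\E[f(\omega+h)]=\E[f\prod_iD_{B_i}(h)]$ and integrate over one block at a time. With the other variables fixed, $f$ is $\cG_{B_i}$-measurable. The same observation gives $\E[fS_{B_i}(h)]=\E[fJ_{B_i}(h)]$ for bounded $\cG_B$-measurable $f$, which is (2).

Taylor's formula gives~\eqref{eq:Taylor} with $D_B,S_B$ in place of $L_B,J_B$, and conditional expectation contracts $L^3$. For~\eqref{eq:Power}, apply the inequality $(1+y)^a\leq1+ay+\frac{a(a-1)}2y^2+C|y|^3$, valid for $y\geq-1$, to $y=L_B(h)-1$.
\end{proof}

\subsection{The stiffness}\label{sec:Stiffness}

We view $\xi\in\R^2$ as the shift equal to $\xi_1$ on horizontal edges, $\xi_2$ on vertical edges and $0$ on plaquettes. We write $\mathbf e=(1,0)$. For an $\ell$-block $B$ there is a number $K_\ell\geq0$ such that
\begin{equation}\label{eq:Isotropy}
I_B(\xi)=\ell^2K_\ell|\xi|^2.
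\end{equation}
Indeed, $\Gamma_B$ does not move the boundary edges owned by $B$, and these contribute $\ell\,\cI|\xi|^2$. The contribution of the other variables is a quadratic form invariant under rotation by $\pi/2$. By Lemma~\ref{lem:Basic}(2), $K_{2\ell}\leq K_\ell$, and we define
\[
K\coloneqq\lim_{\ell\to\infty}K_\ell .
\]

Unless $\cI=0$, we have
\begin{equation}\label{eq:Strict}
K\leq K_2<\cI .
\end{equation}
Indeed, $K_2=\cI$ would make the continuous function $S_B(\mathbf e)$ invariant under the gauge group of a $2$-block. In case (G) it changes when we add $2\pi$ to a horizontal inner edge. In case (C), invariance under a rotation of the central angle forces $V''$ to be constant, hence $V'=0$.

To see why $K$ is the stiffness, let $\varrho$ be the density of $\omega_B$. The partition function on the Nishimori line is $Z_B(\omega)=\int_{\Gamma_B}\varrho(\omega-g)\,dg$, where $\Gamma_B$ is taken modulo $2\pi$ in case (C). Then $L_B(h)=Z_B(\omega-h)/Z_B(\omega)$, and therefore
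\[
K_\ell=-\frac1{\ell^2}\frac{d^2}{dt^2}\Big|_{t=0}\E[\log Z_B(\omega-t\mathbf e)].
\]

\subsection{Vortex profiles}\label{sec:Profiles}

Let $Q$ be an $N$-block. A \emph{boundary datum} is a vector $b\in\{0,\pi,2\pi\}^4$, indexed by the bottom, right, top and left sides, such that $b_1+b_2-b_3-b_4=2\pi n$ with $n\in\{0,\pm1\}$. Let $\cP$ be the set of the $N^2/4$ plaquettes in the concentric square of side $N/2$. For $p\in\cP$ and a $j$-block $B$ with center $c_B$, put $r_p(B)\coloneqq j+|p-c_B|$.

\begin{lemm}[A vortex with prescribed boundary values]\label{lem:Profile}
For each datum $b$ and each $p\in\cP$ there is a $1$-form $v_p$ on $Q$, equal to $b_i/N$ on each edge of the $i$-th side, with $dv_p=2\pi n\mathbf 1_p$. On each $j$-block $B\subset Q$, the shift $h_p\coloneqq(v_p,n\mathbf 1_p)$ satisfies
\begin{equation}\label{eq:Profile}
h_p=\xi_B+O_j\big(r_p(B)^{-2}\big)\quad\text{for some }\xi_B\in\R^2\text{ with }|\xi_B|\leq\frac1{r_p(B)}+\frac CN,
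\end{equation}
where $C$ is absolute. In particular, $|h_p|_B\leq C_j/r_p(B)$.
\end{lemm}

\begin{proof}
Take $Q=[0,N]^2$. On the boundary of the unit square, consider the form equal to $b_i\,dt$ on the $i$-th side, minus $n\,d\arg(z-p/N)$. Its circulation is zero, so it is the differential of a continuous function $\psi$ which is smooth on each side. Extend $\psi$ to the square by adding the horizontal and vertical linear interpolations and subtracting the bilinear interpolation of the corner values. The extension is bounded in $C^2$, uniformly in $p$ and $N$.

Let $v_p(e)$ be the integral over $e$ of $n\,d\arg(z-p)+d[\psi(z/N)]$. At the point $z$, this form has norm at most $|z-p|^{-1}+C/N$ and derivative $O(|z-p|^{-2})$. This gives~\eqref{eq:Profile} when $r_p(B)>4j$. For the other blocks we take $\xi_B=0$ and use that $v_p$ is bounded.
\end{proof}

\section{Setup and strategy}

\subsection{Setup and heuristics for the threshold}

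Tile $Q$ by $j$-blocks, with $N\geq4j$, and fix a boundary datum. For $|t|\leq1$ we define the \emph{vortex chaos}
\begin{equation}\label{eq:Chaos}
\mu_t\coloneqq\frac1{|\cP|}\sum_{p\in\cP}X_p,\qquad X_p\coloneqq\prod_{B}L_B(th_p).
\end{equation}
Let $p$ be uniform in $\cP$ and independent of $\omega$. By Lemma~\ref{lem:Basic}(1),
\begin{equation}\label{eq:Tilt}
\E[f(\omega+th_p)]=\E[f\mu_t]
\end{equation}
whenever $f$ is bounded and invariant under the gauge groups of the $j$-blocks.

For $n=\pm1$, the field $p\mapsto\log X_p$ resembles a log-correlated Gaussian field of variance $\gamma^2\log N$, where $\gamma^2=2\pi t^2K_j$. Kahane's theory of Gaussian multiplicative chaos~\cite{Kahane} suggests that $\mu_t$ is uniformly integrable when $\gamma^2<4$. This is correct.

\begin{prop}[Moments of the vortex chaos]\label{prop:Moments}
Fix $j$ and a boundary datum.
\begin{enumerate}
\item If $2\pi t^2K_j<4$, then $\sup_N\E[\mu_t^{1+s}]<\infty$ for some $s>0$.
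\item For each $\delta>0$ there is $\delta'>0$, independent of $j$, such that $K_j<\delta'$ implies $\limsup_{N\to\infty}\E[(\mu_1-1)^2]\leq\delta$.
\end{enumerate}
\end{prop}

The relevant value is $t=\pm\frac12$, for which the condition in (1) reads $K_j<8/\pi$. Under this condition, both $\omega+\frac12h_p$ and $\omega-\frac12h_p$ look like ordinary samples of the disorder. They differ by a whole vortex, which a gauge-invariant observable cannot detect once it is paired with an antivortex. A positive stiffness, however, provides a gauge-invariant observable that measures the twist produced by such a pair. This contradiction excludes $0<K<8/\pi$.

\subsection{Structure of the proof}

Section~\ref{sec:Jump} makes the preceding argument precise. Section~\ref{sec:Decay} shows that when $K=0$ most large blocks erase their boundary data, and deduces exponential decay by percolation. This proves Theorems~\ref{th:Jump} and~\ref{th:Decay}.

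In the other direction, Section~\ref{sec:Comparison} bounds the disordered model from below by the pure model at temperature $4\sigma$. Section~\ref{sec:Optimal} then reduces Theorem~\ref{th:Order} to an estimate for the dilute Coulomb gas. That estimate and Proposition~\ref{prop:Moments} are proved in Section~\ref{sec:Technical}.

\section{Proof of the main theorems for strong disorder}\label{sec:Strong}

Theorem~\ref{th:Jump} is the combination of Propositions~\ref{prop:Gap} and~\ref{prop:Decay} below. Theorem~\ref{th:Decay} follows from it, because $\cI\leq8/\pi$ implies $K<8/\pi$ by~\eqref{eq:Strict}.

\subsection{The jump of the stiffness}\label{sec:Jump}

\begin{prop}\label{prop:Gap}
If $K<8/\pi$, then $K=0$.
\end{prop}

\begin{proof}
Suppose that $0<K<8/\pi$, and fix $j$ with $K_j<8/\pi$. Let $\ell\geq j$ and $N\geq4\ell$. We will let $N\to\infty$ first and $\ell\to\infty$ afterwards. Tile $\widehat Q=[0,2N]^2$ by $\ell$-blocks $B$, and set
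\[
U\coloneqq\sum_BJ_B(\mathbf e),\qquad W\coloneqq U-J_{\widehat Q}(\mathbf e).
\]
By Lemma~\ref{lem:Basic}(2), $J_{\widehat Q}(\mathbf e)$ is an orthogonal projection of $U$. Hence
\begin{equation}\label{eq:SmallW}
\E[W^2]=4N^2(K_\ell-K_{2N})\leq4N^2(K_\ell-K).
\end{equation}

\medskip
$\bullet$ \textbf{Step 1: a random vortex pair.}
Use the datum $(2\pi,0,0,0)$ in the block $[0,N]\times[N,2N]$ and the datum $(0,0,2\pi,0)$ in $[0,N]^2$. Choose their vortex positions $p$ and $p'$ uniformly, independently of each other and of $\omega$. The two profiles agree on the common side. Extended by zero, they form a shift $h=(v,\mathbf 1_p-\mathbf 1_{p'})\in\Gamma_{\widehat Q}$. Since $J_{\widehat Q}(\mathbf e)$ is invariant under $\Gamma_{\widehat Q}$,
\begin{equation}\label{eq:Delta}
\Delta\coloneqq U(\omega+\tfrac h2)-U(\omega-\tfrac h2)=W(\omega+\tfrac h2)-W(\omega-\tfrac h2).
\end{equation}
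Summing $dv$ against the vertical coordinate gives
\begin{equation}\label{eq:Twist}
\sum_{e\text{ horizontal}}v(e)=2\pi(p_2-p'_2)\geq\pi N.
\end{equation}

\medskip
$\bullet$ \textbf{Step 2: $\Delta$ is large.}
Condition on $p,p'$, and let $r(B)=\min(r_p(B),r_{p'}(B))$. For $t=\pm\frac12$, the mean of $J_B(\mathbf e)(\omega+th)$ is $\E[J_B(\mathbf e)L_B(th)]$. By~\eqref{eq:Taylor}, \eqref{eq:Profile} and the polarization of~\eqref{eq:Isotropy}, this equals
\[
tK_\ell\sum_{\substack{e\text{ horizontal}\\ \text{owned by }B}}v(e)+O_\ell\big(r(B)^{-2}\big).
\]
By~\eqref{eq:Twist}, the mean of $\Delta$ is at least $\pi KN-C_\ell\log N$.

The differences $\Delta_B=J_B(\mathbf e)(\omega+\frac h2)-J_B(\mathbf e)(\omega-\frac h2)$ are independent. For any function $f$ of $\omega_B$, the Cauchy--Schwarz inequality gives $\|f(\cdot\pm\frac h2)\|_{L^2}\leq C_\ell\|f\|_{L^4}$. Approximating $J_B(\mathbf e)$ in $L^4$ by continuous compactly supported functions, we see that $\E[\Delta_B^2]$ is bounded and tends to $0$ with $|h|_B$. As $|h|_B\leq C_\ell/r(B)$, the variance of $\Delta$ is $o(N^2)$, uniformly in $p,p'$. Chebyshev's inequality yields
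\begin{equation}\label{eq:Large}
\lim_{N\to\infty}\PP[\Delta\geq2KN]=1.
\end{equation}

\medskip
$\bullet$ \textbf{Step 3: $\Delta$ is small.}
The function $W$ is invariant under the gauge groups of the $j$-blocks tiling $\widehat Q$. As in~\eqref{eq:Tilt}, for $t=\pm\frac12$,
\[
\PP\big[|W(\omega+th)|\geq KN\big]=\E\big[\mathbf 1_{\{|W|\geq KN\}}\,\mu_t\,\mu_t'\big],
\]
where $\mu_t,\mu_t'$ are the chaoses of the two $N$-blocks, built on $j$-blocks. They are independent. By Proposition~\ref{prop:Moments}(1), $\|\mu_t\mu'_t\|_{L^{1+s}}\leq C_j$ for some $s>0$, and neither $s$ nor $C_j$ depends on $\ell$ or $N$. H\"older's inequality, \eqref{eq:SmallW} and~\eqref{eq:Delta} give
\[
\PP[\Delta\geq2KN]\leq2C_j\Big(\frac{4(K_\ell-K)}{K^2}\Big)^{\frac s{1+s}}.
\]
For $\ell$ large the right side is less than $\frac12$, which contradicts~\eqref{eq:Large}.
\end{proof}

\subsection{Exponential decay at zero stiffness}\label{sec:Decay}

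The next proof applies the erasure argument of~\cite{AMMSS} to blocks instead of edges.

\begin{prop}\label{prop:Decay}
If $K=0$, then there is $N$ such that every $(x,y)$-correlator satisfies $|\E[F]|\leq4\cdot2^{-|x-y|_\infty/N}$.
\end{prop}

\begin{proof}
There are eight boundary data in $\{0,\pi\}^4$. Write $\mu_Q(b)$ for the chaos $\mu_1$ of an $N$-block $Q$ with such a datum $b$. By Proposition~\ref{prop:Moments}(2), we can choose $j$ and then $N$ so that $\E|\mu_Q(b)-1|\leq\frac1{128}$ for all eight data. Decompose
\[
\mu_Q(b)=\mu_Q^-+\nu_Q(b),\qquad\mu_Q^-\coloneqq\min_b\mu_Q(b).
\]
Both terms are nonnegative. The mean $\alpha\coloneqq\E[\nu_Q(b)]=1-\E[\mu_Q^-]$ does not depend on $b$, and $\alpha\leq\frac1{16}$.

We may assume that $x=0$ and $k\coloneqq\lfloor|y|_\infty/N\rfloor-1\geq0$. Tile $\Lambda_{(k+1)N}$ by $N$-blocks. Let $\epsilon_z\in\{0,1\}$ be independent fair bits for $z\in N\Z^2\cap\Lambda_{kN}$, and let $\epsilon_z=0$ at the other points of $N\Z^2$. Give a side of a block the value $\pi$ if the bits at its ends differ, and $0$ otherwise. This defines a datum $b_Q(\epsilon)$ for each block.

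For any choice of vortex positions, the profiles glue to a shift $g\in\Gamma_{\Lambda_{(k+1)N}}$. Integrating along the sides of the blocks shows that $\chi_{0y}(g)=(-1)^{\epsilon_0}$. Moreover, $F$ is invariant under the gauge groups of the $j$-blocks in the tiling, since neither $0$ nor $y$ is interior to one of them. Averaging over the vortex positions and using Lemma~\ref{lem:Basic}(1), we get for each fixed $\epsilon$
\[
\E[F]=(-1)^{\epsilon_0}\,\E\Big[F\prod_Q\mu_Q(b_Q(\epsilon))\Big]
=\sum_{\mathcal S}(-1)^{\epsilon_0}\,\E\Big[F\prod_{Q\in\mathcal S}\nu_Q(b_Q(\epsilon))\prod_{Q\notin\mathcal S}\mu_Q^-\Big],
\]
where $\mathcal S$ runs over the sets of blocks.

Now average over $\epsilon$. Join two points of $N\Z^2$ if they are corners of a common block of $\mathcal S$. If the component of $0$ lies in $\Lambda_{kN}$, then flipping all its bits preserves $b_Q(\epsilon)$ for $Q\in\mathcal S$ and changes the sign $(-1)^{\epsilon_0}$. Such sets $\mathcal S$ contribute zero.

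Any other $\mathcal S$ contributes at most $\alpha^{|\mathcal S|}(1-\alpha)^{|\mathcal S^c|}$ in absolute value. It contains a chain of $k+1$ distinct blocks in which the first has $0$ as a corner and consecutive blocks share a corner. There are at most $4\cdot8^k$ such chains. Hence $|\E[F]|\leq4\cdot8^k\alpha^{k+1}\leq2^{-k}$.
\end{proof}

\section{Proof of the main theorem for weak disorder}

\subsection{Comparison with the pure model}\label{sec:Comparison}

Let $H$ be a finite-dimensional Euclidean space, $\Gamma\subset H$ a closed subgroup, and $\chi$ a continuous character of $\Gamma$. For $t>0$, put
\[
Z_t^\chi(\omega)\coloneqq\int_\Gamma\chi(g)\,e^{-\frac{|\omega-g|^2}{2t}}\,dg,
\]
and write $Z_t$ when $\chi=1$. The following proof uses Riemann's product formula for theta functions, in the spirit of~\cite{RSD}.

\begin{prop}[Comparison at four times the temperature]\label{prop:Comparison}
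If $\omega$ is a standard Gaussian vector in $H$, then
\[
\E\Big[\frac{Z_1^\chi(\omega)}{Z_1(\omega)}\Big]\geq\frac{Z_4^\chi(0)}{Z_4(0)}.
\]
\end{prop}

\begin{proof}
The parallelogram identity gives
\begin{equation}\label{eq:Parallelogram}
\tfrac14|\omega-g|^2+\tfrac14|\omega-g-k|^2=\tfrac12|\omega-\tfrac k2-g|^2+\tfrac18|k|^2 .
\end{equation}
Therefore
\[
Z_2^\chi(\omega)Z_2(\omega)=\int_\Gamma Z_1^\chi(\omega-\tfrac k2)\,e^{-|k|^2/8}\,dk,\qquad
Z_2(\omega)^2=\int_\Gamma Z_1(\omega-\tfrac k2)\,e^{-|k|^2/8}\,dk .
\]
By the Cauchy--Schwarz inequality,
\[
|Z_2^\chi(\omega)|^2\leq\int_\Gamma\frac{|Z_1^\chi|^2}{Z_1}(\omega-\tfrac k2)\,e^{-|k|^2/8}\,dk .
\]
Both sides are $\Gamma$-invariant. Integrating with respect to the quotient Haar measure,
\begin{equation}\label{eq:Integrated}
\int_{H/\Gamma}|Z_2^\chi|^2\leq Z_4(0)\int_{H/\Gamma}\frac{|Z_1^\chi|^2}{Z_1}.
\end{equation}
If $\Phi$ is bounded and $\Phi(\omega+g)=\chi(g)\Phi(\omega)$ for $g\in\Gamma$, unfolding gives
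\[
\int_{H/\Gamma}\overline{Z_t^\chi}\,\Phi=\int_He^{-\frac{|\omega|^2}{2t}}\Phi(\omega)\,d\omega .
\]
With $t=1$ and $\Phi=Z_1^\chi/Z_1$, the last integral in~\eqref{eq:Integrated} equals $(2\pi)^{\dim H/2}\,\E[Z_1^\chi/Z_1]$. With $t=2$ and $\Phi=Z_2^\chi$, and by~\eqref{eq:Parallelogram}, the left side of~\eqref{eq:Integrated} equals $(2\pi)^{\dim H/2}Z_4^\chi(0)$.
\end{proof}

\begin{rema}
The proposition also applies to the usual Villain model on any finite graph. Its averaged correlations at $T=\sigma$ dominate those of the pure Villain model at temperature $4\sigma$. By~\cite{FS}, both alternatives in Theorem~\ref{th:Jump} therefore occur for Gaussian phase shifts taken modulo $2\pi$.
\end{rema}

\subsection{Optimality of the threshold}\label{sec:Optimal}

Let $\Lambda^*$ be the graph of plaquettes of $\Lambda_R$, with graph Laplacian $\Delta_*$. Let $\phi$ be the free field on $\Lambda^*$ with density proportional to $e^{-\|\nabla\phi\|^2/2\beta}$, defined modulo constants in $2\pi\Z$. Its constant mode is uniform. We denote its expectation by $\mathbf E$. For $u:\Lambda^*\to\R$, put
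\[
\Xi(u)\coloneqq\mathbf E\Big[\prod_{p\in\Lambda^*}w(\phi_p+u_p)\Big],\qquad w(t)\coloneqq\sum_{q\in\Z}e^{-\kappa q^2}e^{iqt}.
\]

\begin{prop}[The dilute Coulomb gas above $8\pi$]\label{prop:Coulomb}
Let $\beta>8\pi$ and $\delta,C_0>0$. The following holds for $\kappa\geq\kappa_0(\beta,\delta,C_0)$, all $R$, and all $x\neq y$ in $\Z^2$. If adjacent plaquettes $p,p'\in\Lambda^*$ always satisfy
\begin{equation}\label{eq:Envelope}
\dist(u_p-u_{p'},2\pi\Z)\leq\frac{C_0|x-y|}{(1+|p-x|)(1+|p-y|)},
\end{equation}
then $\Xi(u)\geq(1+|x-y|)^{-\delta}\,\Xi(0)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{th:Order}]
Apply Proposition~\ref{prop:Comparison} to $\Gamma_{\Lambda_R}$ and $\chi_{xy}$, with $|\omega|^2=\|A\|^2/\sigma+\|\eta\|^2/\tau$. It remains to bound from below the mean of $\chi_{xy}$ in the model~\eqref{eq:Villain} with $\omega=0$, $T=4\sigma$ and $\kappa=1/(8\tau)$.

Let $G_x$ be the Green function of $\Lambda_R$ with pole $x$ and zero boundary values. On the inner edges, $1$-forms split orthogonally into gradients of functions vanishing on the boundary and forms $d^*u$, where $d^*$ is the adjoint of $d$. In particular, the unit flow along an inner path from $x$ to $y$ can be written as
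\[
d(G_y-G_x)+\tfrac1{2\pi}d^*u .
\]
For $g=(v,q)$, let $d\lambda$ be the gradient part of $v$. Then
\[
\|v\|^2=\|d\lambda\|^2+4\pi^2\langle q,(-\Delta_*)^{-1}q\rangle,\qquad\chi_{xy}(g)=e^{i(\lambda_y-\lambda_x)}e^{i\langle q,u\rangle},
\]
and $q$ ranges over the integer functions with sum zero. So $\lambda$ is a free field independent of $q$. Expanding the product in $\Xi$ shows that the mean of $\chi_{xy}$ is
\[
\exp\big(-2\sigma\|d(G_y-G_x)\|^2\big)\,\frac{\Xi(u)}{\Xi(0)},\qquad\text{with }\beta=\frac{4\pi^2}{T}=\frac{\pi^2}\sigma>8\pi .
\]
As $R\to\infty$, the norm $\|d(G_y-G_x)\|^2$ tends to the effective resistance $\frac1\pi\log|x-y|+O(1)$.

Modulo $2\pi$ we have $d^*u=-2\pi\,d(G_y-G_x)$. This gives~\eqref{eq:Envelope} for all large $R$, with an absolute $C_0$. Indeed, the whole-plane analogue of $G_y-G_x$ satisfies the required gradient bound by the expansion of the potential kernel~\cite[Theorem~4.4.4]{LL}. The difference of the two functions is harmonic and $O(|x-y|/R)$, so its gradient is $O(|x-y|/R^2)$ in $\Lambda_{R/2}$ by~\cite[Theorem~6.3.8]{LL}. Outside $\Lambda_{R/2}$ the same gradient estimate applies to $G_y-G_x$ itself, after odd reflection across the sides. Proposition~\ref{prop:Coulomb} now concludes the proof for small $\tau$.
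\end{proof}

\section{Moment bounds and the Coulomb gas estimate}\label{sec:Technical}

\subsection{Moments of the vortex chaos}\label{sec:Moments}

For the first bound we split a fractional power over a Whitney decomposition by subadditivity, and then decouple the cross terms. This scheme goes back to Kahane and Peyri\`ere~\cite{KP}, and was developed for chaos measures with singularities by Huang~\cite{Huang}. Our field is not Gaussian, so we decouple with H\"older's inequality rather than by Gaussian comparison.

\begin{proof}[Proof of Proposition~\ref{prop:Moments}]
Write $r_p=r_p(B)$. By~\eqref{eq:Taylor}, \eqref{eq:Isotropy} and~\eqref{eq:Profile},
\begin{gather}
I_B(h_p)\leq\frac{j^2K_j}{r_p^2}+C_j\Big(\frac1{Nr_p}+\frac1{r_p^3}\Big),\label{eq:LocalInfo}\\
e_p(B)\coloneqq\|L_B(th_p)-1\|_{L^2}\leq\frac{Cj\sqrt{K_j}}{r_p}+\frac{C_j}{r_p^2},\label{eq:LocalL2}
\end{gather}
with $C$ absolute. Since likelihood ratios have mean one,
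\begin{equation}\label{eq:Cross}
\E[L_B(th_p)L_B(th_{p'})]\leq\exp\big(e_p(B)e_{p'}(B)\big).
\end{equation}

\medskip
$\bullet$ \textbf{Proof of (1).}
Put $\gamma^2=2\pi t^2K_j<4$. Choose $s\in(0,\frac12]$ such that $a\coloneqq1/(1-s)$ satisfies $a\gamma^2<4$. Since $\E[\mu_t^{1+s}]$ is the average over $p$ of $\E[X_p\mu_t^s]$, it suffices to bound the latter uniformly.

Fix $p$. Partition $\cP$ into $\mathcal A_0=\{|p'-p|<2\}$ and the annuli $\mathcal A_k=\{2^k\leq|p'-p|<2^{k+1}\}$, where $2\leq2^k\leq N$. By subadditivity,
\[
\E[X_p\mu_t^s]\leq\sum_k\E[X_pY_k^s],\qquad Y_k\coloneqq\frac1{|\cP|}\sum_{p'\in\mathcal A_k}X_{p'} .
\]
Write $X_p=X^{\mathrm{in}}X^{\mathrm{out}}$, where $X^{\mathrm{in}}$ collects the blocks with $|p-c_B|<2^{k-1}$. The two factors are independent and have mean one. By H\"older's inequality,
\begin{equation}\label{eq:Holder}
\E[X_pY_k^s]=\E\big[(X^{\mathrm{in}}Y_k)^s\cdot(X^{\mathrm{in}})^{1-s}X^{\mathrm{out}}\big]\leq\E[X^{\mathrm{in}}Y_k]^s\;\E[(X^{\mathrm{out}})^a]^{1/a}.
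\end{equation}

For $p'\in\mathcal A_k$, the blocks in $X^{\mathrm{in}}$ satisfy $r_{p'}\geq2^{k-1}$, and the sum of $1/r_p$ over these blocks is $O(2^k)$. By~\eqref{eq:LocalL2} and~\eqref{eq:Cross}, $\E[X^{\mathrm{in}}X_{p'}]\leq C_j$. Hence
\[
\E[X^{\mathrm{in}}Y_k]\leq C_j(2^k/N)^2 .
\]
Over the blocks in $X^{\mathrm{out}}$, the sum of $j^2/r_p^2$ is at most $2\pi\log(N/2^k)+C_j$. The error terms in~\eqref{eq:Power} and~\eqref{eq:LocalInfo} have bounded sums. Hence
\[
\E[(X^{\mathrm{out}})^a]\leq C_j(N/2^k)^{a(a-1)\gamma^2/2}.
\]
Since $a-1=as$, the right side of~\eqref{eq:Holder} is at most $C_j(2^k/N)^{s(2-a\gamma^2/2)}$. The exponent is positive, so the sum over $k$ is bounded.

\medskip
$\bullet$ \textbf{Proof of (2).}
Put $D=1+|p-p'|\leq N$. Comparison with integrals gives
\[
\sum_B\frac{j^2}{r_pr_{p'}}\leq C\log\frac{2N}D,\qquad\sum_B\frac1{r_p^2r_{p'}}\leq\frac{C_j}{\sqrt D},
\]
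with $C$ absolute. By~\eqref{eq:LocalL2} and~\eqref{eq:Cross}, $\E[X_pX_{p'}]\leq(2N/D)^{CK_j}\exp(C_j/\sqrt D)$. If $CK_j<1$, averaging over $p$ and $p'$ yields
\[
\limsup_{N\to\infty}\E[\mu_1^2]\leq16\int_{[0,\frac12]^2}\int_{[0,\frac12]^2}\Big(\frac2{|z-z'|}\Big)^{CK_j}dz\,dz' .
\]
The right side tends to $1$ as $K_j\to0$, and $\E[\mu_1]=1$.
\end{proof}

\subsection{The dilute Coulomb gas}

We use the expansion into convex combinations and the Jensen argument of Fr\"ohlich and Spencer~\cite{FS}. Marchetti and Klein~\cite{MK} showed, for correlations of external charges, that this method reaches every $\beta>8\pi$ at small activity. We need it for the function $u$, which is regular only modulo $2\pi$, and we give a full proof.

A \emph{factor} is an expression $1+z\cos(\langle\rho,\phi\rangle+\langle n,u\rangle)$, where $z\geq0$, $\rho:\Lambda^*\to\R$, $n:\Lambda^*\to\Z$ and $\sum\rho=\sum n$. This common sum is its \emph{charge}, and the factor is \emph{neutral} if the charge is zero. Its \emph{size} is $ze^{\|n\|_1}$, and its \emph{support} is the union of the supports of $\rho$ and $n$. Each factor carries a \emph{center} in $\Lambda^*$. Its \emph{radius} is the largest distance from the center to a point of the support.

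By Lemma~\ref{lem:Merge}, a product of $m$ factors of sizes $s_1,\dots,s_m$ is a convex combination of the constant $1$ and of single factors. Each of these is built from a nonempty subset $I$ of the $m$ factors and is supported in the union of their supports. Its size is at most
\begin{equation}\label{eq:MergeSize}
3\prod_{i\in I}(m+1)s_i .
\end{equation}
We give it the center of one member of $I$, and we call this operation \emph{merging}.

\begin{proof}[Proof of Proposition~\ref{prop:Coulomb}]
Let $M$ be a large integer. Put $M_k=4^kM$, $\ell_0=1$ and $\ell_{k+1}=M_k\ell_k$. A \emph{$k$-cell} is a square of the grid of mesh $\ell_k$ anchored at the lower left corner of $\Lambda_R$. We write $\mathbb D(c,r)$ for the closed disc with center $c$ and radius $r$. In Steps 1--3 the constants $C$ are absolute.

We claim that for each $k$, $\Xi(u)$ is a convex combination of expectations of products of factors. The coefficients and the data $(z,\rho,n)$ do not depend on $u$, and each product consists of:
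\begin{itemize}
\item \emph{active} factors of radius at most $5\ell_k$ and size at most $M_k^{-5}$, with at most one center in each $k$-cell;
\item for each $i<k$, neutral factors \emph{frozen at level $i$}, of radius at most $5\ell_i$ and size at most $CM_i^{-3}$, whose centers are more than $\ell_{i+1}$ apart.
\end{itemize}
For $k=0$ this holds when $\kappa$ is large in terms of $M$, because
\[
w(t)=\sum_{q\geq1}2^{-q}\big(1+2^{q+1}e^{-\kappa q^2}\cos qt\big).
\]
Steps 1--3 pass from $k$ to $k+1$. We write $\ell'=\ell_{k+1}$ and treat each term of the convex combination separately.

\medskip
$\bullet$ \textbf{Step 1: merging.}
Call a factor \emph{simple} if it is built from exactly one active factor of stage $k$, and \emph{composite} if it is built from several. We perform three operations in order.
\begin{enumerate}
\item In each $(k+1)$-cell, merge the at most $M_k^2$ active factors centered there.
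\item As long as two simple factors have centers within distance $\ell'$, merge them.
\item As long as a simple and a composite factor have centers within distance $3\ell'$, merge them. If the outcome involves the composite factor, keep its center.
\end{enumerate}
Centers never move, and after (1) each $(k+1)$-cell contains at most one. Every later merger deletes a center, so each center takes part in a bounded number of mergers. By~\eqref{eq:MergeSize}, the final simple factors have size at most $CM_k^{-3}$, and the final composite factors have size at most $CM_k^{-6}\leq M_{k+1}^{-5}$.

Composite factors have radius at most $2\ell'$ after (2), and at most $5\ell'$ after (3). They remain active at stage $k+1$. Neutral simple factors are frozen at level $k$.

Let $c$ be the center of a final simple factor. Consider a point in the support of another factor produced in this step. Either it is within $2\ell'$ of a composite center, which is more than $3\ell'$ from $c$. Or it is within $5\ell_k$ of the center of another factor that was simple after (2), and that center is more than $\ell'$ from $c$. In both cases the point lies outside $\mathbb D(c,\ell'/2)$.

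\medskip
$\bullet$ \textbf{Step 2: a test function.}
We construct $f:\Lambda^*\to\R$, equal to $1$ on $\mathbb D(c,5\ell_k)$, zero outside $\mathbb D(c,\ell'/3)$ and constant on the support of each frozen factor of level less than $k$, such that
\begin{equation}\label{eq:Energy}
\|\nabla f\|^2\leq\frac{2\pi+o(1)}{\log M_k}.
\end{equation}
Here $o(1)$ tends to $0$ as $M\to\infty$, uniformly in everything else.

Let $f_0$ be the continuous radial function equal to $1$ on $\mathbb D(c,10\ell_k)$, zero outside $\mathbb D(c,\ell'/4)$ and harmonic in between. Put $\lambda=\log(M_k/40)$. Then $|\nabla f_0(z)|\leq1/(\lambda|z-c|)$, and comparison with an integral shows that the lattice energy of $f_0$ is at most $(2\pi\lambda+C)/\lambda^2$.

For $i<k$ we define a map $\Psi_i$ of the plane. In the disc of radius $20\ell_i$ around each center frozen at level $i$, it is the radial map $r\mapsto2(r-10\ell_i)_+$. Elsewhere it is the identity. It is $2$-Lipschitz and moves points by at most $10\ell_i$. Thus $\Psi_{i-1}\circ\dots\circ\Psi_0$ moves points by at most $\ell_i$, for every $i\leq k$. It follows that $\Psi\coloneqq\Psi_{k-1}\circ\dots\circ\Psi_0$ is constant on each support frozen at a level $i<k$. The function $f\coloneqq f_0\circ\Psi$ therefore has the required values.

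An edge of $\Lambda^*$ has \emph{type $i$} if $i<k$ is the largest level having a frozen center within $21\ell_i$ of the edge. On edges without a type, $f=f_0$. On an edge of type $i$ the maps $\Psi_{i'}$ with $i'>i$ have no effect, so $\Psi$ is $2^{i+1}$-Lipschitz there. If such an edge is at distance $r$ from $c$, the increment of $f$ is at most $C2^i/(\lambda r)$, and it vanishes unless $\ell_k\leq r\leq\ell'$. By the separation of the frozen centers, each $k$-cell meets at most $C\ell_k^2M_i^{-2}$ edges of type $i$. Hence
\[
\|\nabla f\|^2\leq\frac1{\lambda^2}\Big(2\pi\lambda+C+C\log M_k\sum_{i\geq0}4^iM_i^{-2}\Big),
\]
which gives~\eqref{eq:Energy}.

\medskip
$\bullet$ \textbf{Step 3: integrating out one mode.}
Suppose that the simple factor at $c$ has charge $q\neq0$. Its density satisfies $\langle\rho,f\rangle=q$. The density of every other factor is orthogonal to $f$, by neutrality or by disjointness of supports. If $f=1$ on all of $\Lambda^*$, averaging over the constant mode of $\phi$ replaces the factor by $1$.

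Otherwise $t=\langle\nabla\phi,\nabla f\rangle/\|\nabla f\|^2$ is a centered Gaussian of variance $\beta/\|\nabla f\|^2$, independent of $\phi-tf$. Only our factor depends on $t$. Integrating over $t$ leaves $n$ unchanged and makes the replacements
\[
z\to z\exp\Big(-\frac{\beta q^2}{2\|\nabla f\|^2}\Big),\qquad\rho\to\rho+\frac{q\,\Delta_*f}{\|\nabla f\|^2}.
\]
The charge is preserved, and the new support lies in $\mathbb D(c,\ell'/2)$. These discs are disjoint, so we can treat all charged simple factors in turn. By~\eqref{eq:Energy}, their new size is at most
\[
CM_k^{-3-\frac\beta{4\pi}+o(1)}\leq M_{k+1}^{-5}
\]
for large $M$, because $\beta>8\pi$. They remain active, and the claim holds at stage $k+1$.

\medskip
$\bullet$ \textbf{Step 4: Jensen's inequality and conclusion.}
Once $\ell_k$ exceeds the diameter of $\Lambda_R$, at most one active factor is left, and the next stage freezes or removes it. So it suffices to prove the inequality for a product of frozen factors. For large $M$ these have $z\leq\frac12$.

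Let $\nu$ be the probability measure obtained by weighting the law of $\phi$ with this product at $u=0$. It is invariant under $\phi\mapsto-\phi$. For one factor, write $\vartheta=\langle\rho,\phi\rangle$, $\alpha=\langle n,u\rangle$ and $\varphi(t)=\log(1+z\cos t)$. By Jensen's inequality and symmetry, the logarithm of the ratio of the expectations at $u$ and at $0$ is at least
\[
\sum_{\text{factors}}\frac12\int\big(\varphi(\vartheta+\alpha)+\varphi(\vartheta-\alpha)-2\varphi(\vartheta)\big)\,d\nu\geq-C\sum_{\text{factors}}z\dist(\alpha,2\pi\Z)^2 .
\]

At level $i$, a bounded number of centers lie within $20\ell_i$ of $x$ or $y$. For any other center $c$, the number $\alpha$ is a sum of $\|n\|_1/2$ differences $u_p-u_{p'}$ with $p,p'\in\mathbb D(c,5\ell_i)$, because $n$ is neutral and integer-valued. By~\eqref{eq:Envelope},
\[
\dist(\alpha,2\pi\Z)\leq C\|n\|_1\frac{\ell_i|x-y|}{|c-x||c-y|},
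\]
where $C$ now depends on $C_0$. Also $z(1+\|n\|_1^2)\leq CM_i^{-3}$. As the centers are more than $\ell_i$ apart, level $i$ contributes at most $CM_i^{-3}\log(1+|x-y|)$ to the sum. The ratio is therefore at least $(1+|x-y|)^{-CM^{-3}}$. We choose $M$ large, and then $\kappa_0$.
\end{proof}

\appendix
\section{An elementary identity}

This is a weighted form of the trigonometric identity used in~\cite{FS}.

\begin{lemm}[Merging cosines]\label{lem:Merge}
Let $z_1,\dots,z_m\geq0$. There are probability weights $c_\epsilon$ and numbers $z_\epsilon\geq0$, indexed by $\epsilon\in\{0,\pm1\}^m$, such that for all real $\vartheta_1,\dots,\vartheta_m$,
\[
\prod_{i=1}^m(1+z_i\cos\vartheta_i)=\sum_\epsilon c_\epsilon\Big(1+z_\epsilon\cos\sum_i\epsilon_i\vartheta_i\Big).
\]
Moreover $z_0=0$, and $z_\epsilon\leq3\prod_{\epsilon_i\neq0}(m+1)z_i$ for $\epsilon\neq0$.
\end{lemm}

\begin{proof}
Writing the cosines as exponentials, the product equals $1+\sum_{\epsilon\neq0}a_\epsilon\cos\sum_i\epsilon_i\vartheta_i$, with $a_\epsilon=\prod_{\epsilon_i\neq0}(z_i/2)$. Let $c_\epsilon$ be the product law under which each coordinate takes each of the values $\pm1$ with probability $\frac1{2(m+1)}$. For $\epsilon\neq0$, set $z_\epsilon=a_\epsilon/c_\epsilon$. The bound follows from $(1+\frac1m)^m\leq3$.
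\end{proof}

\begin{thebibliography}{AMMSS18}

\bibitem[AMMSS18]{AMMSS} E. Abbe, L. Massouli\'e, A. Montanari, A. Sly and N. Srivastava. Group synchronization on grids. \emph{Math. Stat. Learn.} 1, 2018. arXiv:1706.08561.

\bibitem[APV09]{APV} V. Alba, A. Pelissetto and E. Vicari. Quasi-long-range order in the 2D XY model with random phase shifts. arXiv:0901.4682, 2009.

\bibitem[CF95]{CF} M.-C. Cha and H. A. Fertig. Disorder-induced phase transitions in two-dimensional crystals. \emph{Phys. Rev. Lett.} 74:4867, 1995.

\bibitem[CLD00]{CLD} D. Carpentier and P. Le Doussal. Topological transitions and freezing in XY models and Coulomb gases with quenched disorder: renormalization via traveling waves. \emph{Nucl. Phys. B} 588:565, 2000.

\bibitem[DEG26]{DEG} P. Dario, D. van Engelenburg and C. Garban. The impact of disorder and non-convex interactions on delocalisation of height functions. arXiv:2604.24743, 2026.

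\bibitem[DG25]{DG} P. Dario and C. Garban. Phase transitions for the XY model in non-uniformly elliptic and Poisson--Voronoi environments. \emph{Comm. Math. Phys.} 406, article 101, 2025.

\bibitem[FS81]{FS} J. Fr\"ohlich and T. Spencer. The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. \emph{Comm. Math. Phys.} 81:527--602, 1981.

\bibitem[GS22]{GS} C. Garban and T. Spencer. Continuous symmetry breaking along the Nishimori line. \emph{J. Math. Phys.} 63, 2022. arXiv:2109.01617.

\bibitem[Hua23]{Huang} Y. Huang. Moment bounds for Gaussian multiplicative chaos with higher-dimensional singularities. arXiv:2302.06097, 2023.

\bibitem[Kah85]{Kahane} J.-P. Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec} 9:105--150, 1985.

\bibitem[KP76]{KP} J.-P. Kahane and J. Peyri\`ere. Sur certaines martingales de Benoit Mandelbrot. \emph{Adv. Math.} 22:131--145, 1976.

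\bibitem[LL10]{LL} G. F. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

\bibitem[MK91]{MK} D. H. U. Marchetti and A. Klein. Power-law falloff in two-dimensional Coulomb gases at inverse temperature $\beta>8\pi$. \emph{J. Stat. Phys.} 64:135--162, 1991.

\bibitem[MW99]{MW} C. Mudry and X.-G. Wen. Does quasi-long-range order in the two-dimensional XY model really survive weak random phase fluctuations? \emph{Nucl. Phys. B} 549:613, 1999.

\bibitem[NK77]{NK} D. R. Nelson and J. M. Kosterlitz. Universal jump in the superfluid density of two-dimensional superfluids. \emph{Phys. Rev. Lett.} 39:1201, 1977.

\bibitem[NSKL95]{NSKL} T. Nattermann, S. Scheidl, S. E. Korshunov and M. S. Li. Absence of reentrance in the two-dimensional XY-model with random phase shifts. \emph{J. Phys. I France} 5:565, 1995.

\bibitem[ON93]{ON} Y. Ozeki and H. Nishimori. Phase diagram of gauge glasses. \emph{J. Phys. A} 26:3399, 1993.

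\bibitem[PW20]{PW} Y. Polyanskiy and Y. Wu. Application of the information-percolation method to reconstruction problems on graphs. \emph{Math. Stat. Learn.} 2, 2020. arXiv:1806.04195.

\bibitem[RSD17]{RSD} O. Regev and N. Stephens-Davidowitz. An inequality for Gaussians on lattices. \emph{SIAM J. Discrete Math.} 31:749--757, 2017.

\bibitem[RSN83]{RSN} M. Rubinstein, B. Shraiman and D. R. Nelson. Two-dimensional XY magnets with random Dzyaloshinskii--Moriya interactions. \emph{Phys. Rev. B} 27:1800, 1983.

\end{thebibliography}

\end{document}
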